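\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{const}[lemma]{Construction}
\numberwithin{equation}{section}

\title{Floating Bodies of Equilibrium with Group Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ulam asked whether a homogeneous solid that floats in equilibrium in every
position must be a ball. At density $1/2$ and in dimension $n\ge3$, the known
convex counterexamples are bodies of revolution. We prove that every smooth odd
function on the sphere gives the water planes of a convex body of density $1/2$
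that floats in every position. Once a large scale parameter is fixed, this body
is unique among all convex bodies. As a consequence, we determine which closed
subgroups of $O(n)$ force a solution to be a ball, and we show that a finite
subgroup is the symmetry group of a solution exactly when it does not contain
$-I$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a pair of integral equations on the unit sphere,
\begin{equation}\label{eq}
\int_K\sgn\big(\ip xu-p(u)\big)\,dx=0,\qquad
\int_K\big|\ip xu-p(u)\big|\,dx=q(u),\qquad u\in\sn,
\end{equation}
where $p$ is a given odd function, $q$ is a given positive even function, and
the unknown is a convex body $K$ in $\rn$. Every convex body satisfies
\eqref{eq} for exactly one pair $(p_K,q_K)$. If $K$ has half the density of
water, then the hyperplanes $\ip xu=p_K(u)$ are its water planes, whose envelope
is the \emph{surface of flotation}, and $q_K/V(K)$ is the support function of
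its \emph{surface of buoyancy} with respect to the centroid. The body floats in
equilibrium in every position if and only if $q_K$ is constant
(Lemma~\ref{float}). In that case we call $K$ an \emph{Ulam body}.

Problem 19 of the Scottish Book \cite{Mau} asks whether only balls float in
every position. Since Ryabogin \cite{Rya} showed that the answer is negative,
what remains at density $1/2$ is to find the solutions.

\begin{problem}[Ulam's problem at density $1/2$]\label{P1}
Which convex bodies in $\rn$ are Ulam bodies? In particular, must an Ulam body
be a body of revolution if $n\ge3$, and which symmetries can it have?
\end{problem}

Wegner \cite{Weg09} proposed to recover such a body from its water planes. This
is a problem of Minkowski type.

\begin{problem}[Prescribed flotation]\label{P2}
For which functions $p$ on $\sn$ is there an Ulam body $K$ with $p_K=p$, and to
what extent is $K$ unique?
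\end{problem}

The following is known at density $1/2$.
\begin{itemize}
\item $n=2$. Auerbach \cite{Aue} showed that the solutions are bounded by
Zindler curves. These are traced by the ends of a segment of fixed length whose
midpoint moves along the curve of flotation.
\item $n\ge3$.
\begin{itemize}
\item[--] An origin-symmetric Ulam body is a ball, by Schneider \cite{Sch70} and
Falconer \cite{Fal}; see also \cite{FSWZ}. This is the case $p=0$.
\item[--] Wegner predicted a large set of solutions \cite{Weg08} and expanded
them as formal power series around the ball \cite{Weg09}.
\item[--] V\'arkonyi \cite{Var} found non-convex solids of revolution that float
in every position in $\R^3$.
\item[--] Ryabogin \cite{Rya} constructed non-spherical strictly convex Ulam
bodies of revolution in every dimension.
\end{itemize}
\end{itemize}
The last two constructions reduce the problem to equations in one variable. To
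our knowledge, no Ulam body without an axis of revolution was known for any
$n\ge3$.

We solve Problem~\ref{P2} for smooth $p$ and answer the two specific questions
in Problem~\ref{P1}. Our symmetry statements use the setting of B\"or\"oczky, Kov\'acs,
Mui and Zhang \cite{BKMZ}, who solved the $L_p$ dual Minkowski problem after
replacing evenness of the data by invariance under a closed subgroup
$G\subset O(n)$ without non-zero fixed points. Such a group still keeps the
centroid at the origin, but it may have odd invariant functions. For
\eqref{eq}, origin-symmetry forces $p=0$, whereas
each smooth odd invariant turns out to produce a $G$-invariant Ulam body.

From now on $n\ge3$. A convex body is of class $C^\infty_+$ if its boundary is
smooth and has positive Gauss curvature.

\begin{theo}\label{main}
Let $G$ be a closed subgroup of $O(n)$, possibly trivial, and let
$p\in C^\infty(\sn)$ be odd and $G$-invariant. For every sufficiently large
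constant $c$ there is exactly one convex body $K$ with $p_K=p$ and
$q_K\equiv c$. It is a $G$-invariant Ulam body of class $C^\infty_+$. If $G$ has
no non-zero fixed point and $p\ne0$, then $K$ has its centroid at the origin and
has no center of symmetry.
\end{theo}

Oddness of $p$ is necessary, and so is a lower bound on $c$ unless $p$ is linear
(see the remark after Lemma~\ref{compact}). For example, $p(u)=u_1u_2u_3$ yields
Ulam bodies in $\R^3$ whose symmetry group is that of a regular tetrahedron. The
next theorem shows exactly how far the result of Schneider and Falconer extends.

\begin{theo}\label{groups}
Let $G$ be a closed subgroup of $O(n)$.
\begin{itemize}
\item[\rm(1)] There is a $G$-invariant Ulam body other than a ball if and only
if some orbit of $G$ is not origin-symmetric.
\item[\rm(2)] If $G$ is finite, then it is the full symmetry group of an Ulam
body if and only if $-I\notin G$. In particular, there are Ulam bodies with no
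symmetry at all.
\end{itemize}
\end{theo}

Theorem~\ref{main} follows by scaling from a statement about general $q$.
Neighborhoods of smooth functions are taken in the $C^\infty$ topology.

\begin{theo}\label{general}
Let $K_0$ be an origin-symmetric convex body of class $C^\infty_+$. For all odd
$p$ and even $q$ in a neighborhood of $(0,q_{K_0})$, exactly one convex body $K$
solves \eqref{eq}. It is of class $C^\infty_+$ and depends smoothly on $(p,q)$.
\end{theo}

Thus the smooth Ulam bodies near the ball form an infinite-dimensional manifold
with coordinates $(p,c)$. In the uniqueness statements, the competing body is
not assumed to be smooth or close to $K_0$. Our last result says that almost
half of the boundary of an Ulam body can be designed freely.

\begin{theo}\label{extension}
Let $G$ be a closed subgroup of $O(n)$, and let $\Omega\subset\sn$ be a compact
$G$-invariant set with $\Omega\cap(-\Omega)=\emptyset$. Every $G$-invariant
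smooth function sufficiently close to $1$ agrees on $\Omega$ with the radial
function of a $G$-invariant Ulam body of class $C^\infty_+$.
\end{theo}

From \cite{BKMZ} we take the invariant setting, Haar averaging and the use of
generic orbits. We know no variational formulation of \eqref{eq}, so we
use the Nash--Moser theorem. Here we follow Guillemin's
construction of Zoll surfaces \cite{Gui} and its extension by Ambrozio, Marques
and Neves \cite{AMN}, where a Radon-type transform $T$ is inverted on the right
by $T^*(TT^*)^{-1}$. Two further steps give uniqueness. Lemma~\ref{injective}
shows that our $T$ is injective, although the incidence between boundary points
and water planes is not preserved by the antipodal map of the points.
Lemma~\ref{unique} then uses convexity in place of regularity.

We do not treat other densities, non-smooth $p$, or the convergence of Wegner's
series. For recent work on the planar problem see \cite{AKZ,MR}, for flotation
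of polytopes see \cite{DHM}, and for further Minkowski problems with group
symmetry see \cite{BMZ,Shan}. The survey \cite{ARSY} describes many related
questions.

\section{Preliminaries and the Functions of Flotation and Buoyancy}

General references are \cite{Gro,Sch14}. We write $S=\sn$, and $B^n$ for the
unit ball. If the origin is interior to a convex body $K$, its \emph{gauge}
$\gamma_K=1/\rho_K$ is the reciprocal of its radial function. It is convex and
homogeneous of degree $1$. The restrictions to $S$ of the gauges of
$C^\infty_+$ bodies form an open subset of $C^\infty(S)$.

Since a median minimizes the mean deviation,
\begin{equation}\label{min}
q_K(u)=\min_{t\in\R}\int_K|\ip xu-t|\,dx .
\end{equation}
For $\lambda>0$, $g\in O(n)$ and $z\in\rn$,
\begin{equation}\label{equiv}
p_{\lambda gK+z}(u)=\lambda p_K(g^{-1}u)+\ip zu,\qquad
q_{\lambda gK+z}(u)=\lambda^{n+1}q_K(g^{-1}u).
\end{equation}
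In particular, $p_K$ is linear if $K$ has a center of symmetry.

At density $1/2$, the body $K$ is in equilibrium with vertical direction $u$ if
the centroids of the two halves cut by the water plane lie on a vertical line,
that is, if
\[
b(u)=\int_K\sgn\big(\ip xu-p_K(u)\big)\,x\,dx
\]
is parallel to $u$. The following fact is classical.

\begin{lemma}\label{float}
The body $K$ is in equilibrium for all $u\in S$ if and only if $q_K$ is
constant.
\end{lemma}

\begin{proof}
By the first equation in \eqref{eq},
\[
\ip{b(u)}v=\int_K\sgn\big(\ip xu-p_K(u)\big)\big(\ip xv-p_K(v)\big)\,dx
\le q_K(v),
\]
with equality for $v=u$. If $q_K\equiv c$, this gives $b(u)=cu$. Conversely, if
$b(u)$ is always parallel to $u$, then $q_K(u)\ip uv\le q_K(v)$ for all $u,v$.
Hence $q_K(u)-q_K(v)=O(|u-v|^2)$, and $q_K$ is constant.
\end{proof}

Let $H^s$ be the Sobolev space on $S$ with norm $\|(1-\Delta)^{s/2}f\|_{L^2}$.
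Adjoints are taken with respect to the $L^2$ pairing. The letter $X$ denotes any
of the rotation fields $v_i\partial_j-v_j\partial_i$, $i<j$. These fields span
the tangent spaces, preserve parity and commute with $\Delta=\sum X^2$. So
$\|f\|_{H^{s+1}}$ is comparable to $\|f\|_{H^s}+\sum\|Xf\|_{H^s}$.

The hemispherical and cosine transforms are
\[
\HH f(u)=\int_S\sgn\ip uv\,f(v)\,dv,\qquad \CC f(u)=\int_S|\ip uv|\,f(v)\,dv .
\]
The first annihilates even functions and the second annihilates odd functions.
On the remaining spherical harmonics of degree $k$ they act by non-zero scalars,
of absolute value comparable to $k^{-n/2}$ and $(1+k)^{-n/2-1}$ respectively
(\cite[Section 3.4]{Gro} and Stirling's formula). Thus
\begin{equation}\label{iso}
\HH:H^s_{\rm odd}\to H^{s+n/2}_{\rm odd}\quad\text{and}\quad
\CC:H^s_{\rm even}\to H^{s+n/2+1}_{\rm even}
\end{equation}
are isomorphisms for every $s$.

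\begin{lemma}\label{compact}
Let $K_0$ be an origin-symmetric convex body. If $L_i$ are convex bodies with
$p_{L_i}\to0$ and $q_{L_i}\to q_{K_0}$ uniformly, then $L_i\to K_0$ in the
Hausdorff metric. Hence $\gamma_{L_i}\to\gamma_{K_0}$ uniformly on $S$.
\end{lemma}

\begin{proof}
For an ellipsoid $E$, the number $q_E(u)$ is a dimensional constant times the
product of $V(E)$ and the width of $E$ in direction $u$. By \eqref{min}, $q_L$
increases with $L$. So $q_{L_i}$ is comparable to $q_{E_i}$, where $E_i$ is the
John ellipsoid of $L_i$. All semi-axes of $E_i$ are therefore comparable to
$1/V(E_i)$, and hence to $1$. The water planes with normals $e_1,\dots,e_n$ meet
$L_i$, so the $L_i$ lie in a fixed ball.

By Blaschke's selection theorem, it suffices to identify a subsequential limit
$L$. It has interior points and solves \eqref{eq} with $p=0$ and $q=q_{K_0}$.
Every hyperplane through the origin bisects $L$, so the origin is interior to
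$L$. In polar coordinates, $\HH\rho_L^n=0$ and
$\CC\rho_L^{n+1}=\CC\rho_{K_0}^{n+1}$. By \eqref{iso}, the first equation shows
that $\rho_L$ is even, and then the second shows that $L=K_0$.
\end{proof}

\noindent{\bf Remark.} The same comparison shows that a body with $q_K\equiv c$
has diameter at most $C_nc^{1/(n+1)}$. Hence
$|p_K(u)-\ip xu|\le C_nc^{1/(n+1)}$ for all $x\in K$, which bounds $c$ from
below if $p_K$ is a given non-linear function.

\medskip

We use the tame calculus of Hamilton \cite{Ham}. Our spaces are finite products
of spaces of smooth functions on closed manifolds, possibly required to be odd,
even or $G$-invariant. They are tame Fr\'echet spaces, since averaging projects
onto these subspaces boundedly in each $C^k$ norm. A continuous map $P$ is
\emph{tame} if, near each point, there is an $M$ such that
$\|P(f)\|_{C^k}\le C_k(1+\|f\|_{C^{k+M}})$ for all $k$. It is \emph{smooth tame}
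if it is smooth and it and all its derivatives are tame. Nonlinear differential
operators, composition of functions and inversion of diffeomorphisms are smooth
tame, and so are compositions of smooth tame maps \cite[Section II.2]{Ham}.

\begin{theo}[Hamilton {\cite[II.3.1.1, III.1.1.1, III.1.1.3]{Ham}}]\label{NM}
\
\begin{itemize}
\item[\rm(1)] If a smooth tame family of invertible linear maps has a continuous
and tame family of inverses, then the family of inverses is smooth tame.
\item[\rm(2)] Let $P$ be a smooth tame map from an open subset of a tame space
to a tame space. If $DP$ has a smooth tame family of inverses, then $P$ is
locally invertible, with smooth tame local inverses.
\item[\rm(3)] If in {\rm(2)} the derivative only has a smooth tame family of
right inverses, then $P$ maps each neighborhood of a point $f$ onto a
neighborhood of $P(f)$.
\end{itemize}
\end{theo}

\section{Classes of Odd Functions with Group Symmetry}

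This section supplies the data for Theorem~\ref{main}. Suppose that $G$ has no
non-zero fixed point. The centroid of a $G$-invariant body is fixed by $G$, so
it is the origin. For the same reason, no non-zero $G$-invariant function is
linear. Many such groups with $-I\notin G$ are listed in \cite[Section 3]{BKMZ}.
Two groups with explicit odd invariants are:
\begin{itemize}
\item the symmetry group of a regular simplex with vertices
$v_0,\dots,v_n\in S$, with $p(u)=\sum_i\ip u{v_i}^3$;
\item $SO(3)$ acting by conjugation on the five-dimensional space of traceless
symmetric $3\times3$ matrices, with $p(u)=\det u$.
\end{itemize}

\begin{const}[\bf Odd invariants of a closed group]\label{C1}
If a closed subgroup $G\subset O(n)$ has an orbit that is not origin-symmetric,
then there is a non-linear, odd, $G$-invariant function $p\in C^\infty(S)$.
\end{const}

\begin{proof}
For some $x\in S$, the orbits $Gx$ and $-Gx$ are distinct, and thus are disjoint
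compact sets. Average a non-negative bump function concentrated near $x$ with
respect to the Haar measure of $G$. This gives a non-zero invariant function
$\beta$ whose support is disjoint from its reflection in the origin. The
function $p(u)=\beta(u)-\beta(-u)$ is non-zero. Since $S$ is connected, $p$
vanishes on a non-empty open set, so it is not linear.
\end{proof}

\begin{const}[\bf Odd functions with a given finite stabilizer]\label{C2}
If $G\subset O(n)$ is finite and $-I\notin G$, then there is an odd
$p\in C^\infty(S)$, orthogonal to all linear functions, with
$\{g\in O(n):p\circ g=p\}=G$.
\end{const}

\begin{proof}
For $g\in G\setminus\{I\}$, the equations $gx=x$ and $gx=-x$ define proper
subspaces. As in \cite{BKMZ}, choose $x_0\in S$ outside all of them. The $2|G|$
points $\pm gx_0$ are distinct; let $d$ be their least mutual distance. Take
linearly independent $x_1,\dots,x_n\in S$ within distance $d/5$ of $x_0$. Choose
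distinct radii $r_1,\dots,r_n$ so small that the closed caps of radius $r_i$
about the points $\pm gx_i$ are pairwise disjoint. Let
$\beta_i\in C^\infty[-1,1]$ have support $[\cos r_i,1]$ and satisfy
$\beta_i(1)=1$ and $\int_S\beta_i(u_1)u_1\,du=0$. Then
\[
p(u)=\sum_{i=1}^n\sum_{g\in G}
\big(\beta_i(\ip u{gx_i})-\beta_i(-\ip u{gx_i})\big)
\]
is odd, $G$-invariant and orthogonal to linear functions.

Let $g'\in O(n)$ preserve $p$. It permutes the caps, preserving their radii and
the values of $p$ at their centers. So $g'x_i=g_ix_i$ with $g_i\in G$. The
distance from $g'x_i$ to $g'x_1$ is at most $2d/5$, while it would be at least
$3d/5$ if $g_i\neq g_1$. Hence $g'$ agrees with $g_1$ on a basis.
\end{proof}

\section{Estimates for Perturbed Hemispherical and Cosine Transforms}

Put $\sigma_0(t)=\sgn t$, $\sigma_1(t)=|t|$ and $\Phi_0(u,v)=\ip uv$. For real
$\Phi,a\in C^\infty(S\times S)$ and $j\in\{0,1\}$, define
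\[
R_j[\Phi,a]f(u)=\int_S\sigma_j(\Phi(u,v))\,a(u,v)f(v)\,dv .
\]
Throughout this section $\Xi=\Phi-\Phi_0$ is small in $C^2$. No parity is
assumed, so every statement also holds with the roles of $u$ and $v$ exchanged.
In particular, it holds for the adjoint operators.

\begin{lemma}\label{tame}
The map $(\Phi,a,f)\mapsto R_j[\Phi,a]f\in C^\infty(S)$ is smooth tame.
\end{lemma}

\begin{proof}
The vector $\Theta=v+\Xi(u,v)u$ satisfies $\ip u\Theta=\Phi(u,v)$, and
$(u,v)\mapsto(u,\Theta/|\Theta|)$ is a diffeomorphism of $S\times S$. After this
change of variables the integral becomes $\int_S\sigma_j(\ip uv)b(u,v)\,dv$,
where $b$ is a smooth tame function of $(\Phi,a,f)$. The last integral is linear
in $b$ and commutes with rotations. Applying rotation fields shows that it is
bounded from $C^k(S\times S)$ to $C^k(S)$.
\end{proof}

We cannot compare $R_j[\Phi,a]$ with $R_j[\Phi_0,a]$ in the sharp operator
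norms, because their kernels are singular on different sets. The products in the
next lemma are singular only on the diagonal, and can be compared.

\begin{lemma}\label{kernel}
Let $i,j\in\{0,1\}$ and $s\in\R$. Let $a\in C^\infty(S\times S\times S)$ vanish
whenever its first two arguments have spherical distance at least $3\pi/4$, and
let $N$ be the operator with kernel
\[
N(u,u')=\int_S\sigma_i(\Phi(u,v))\,\sigma_j(\Phi(u',v))\,a(u,u',v)\,dv .
\]
Then $N:H^s\to H^{s+n+i+j}$ is bounded. In this operator norm, $N$ depends
continuously on $(\Phi,a)$, and its conjugate by $g\in O(n)$ depends smoothly on
$g$. For $(\Phi,a)$ near a given pair $(\Phi_0,a_0)$, every $k$-fold commutator
of $N$ with rotation fields has norm at most
\[
C_k\big(1+\|\Phi\|_{C^{k+M}}+\|a\|_{C^{k+M}}\big),
\]
where $M$ does not depend on $k$.
\end{lemma}

\begin{proof}
Write $u'=u\cos r+e\sin r$, where $e\perp u$ is a unit vector and
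$0\le r\le\pi$. Put $l=1+i+j$. We first show that
\begin{equation}\label{split}
N(u,u')=N_0(u,u')+r^{l}N_1(u,e,r),
\end{equation}
where $N_0,N_1$ are smooth functions that depend tamely on $(\Phi,a)$, and
$N_1=0$ for $r\ge3\pi/4$.

For $xy\ne0$ we have
$\sigma_i(x)\sigma_j(y)=x^iy^j-2x^iy^j\mathbf 1_{\{xy<0\}}$. The first term
gives $N_0$. To treat the second, let $\zeta$ be a smooth function on
$\R/2\pi\mathbb Z$ that equals $1$ on $[0,3\pi/4]$ and vanishes near $\pi$. Put
\[
\Theta=v+\Xi(u,v)\,u+\zeta(r)\,\frac{\Xi(u',v)-\Xi(u,v)\cos r}{\sin r}\,e .
\]
The numerator vanishes at $r=0$. So $\Theta$ is smooth in $(u,e,r,v)$ for all
$r\in\R/2\pi\mathbb Z$, and $\|\Theta-v\|_{C^k}\le C_k\|\Xi\|_{C^{k+1}}$. Hence
$v\mapsto\Theta/|\Theta|$ is a diffeomorphism of $S$. For $0\le r\le3\pi/4$,
\[
\ip u\Theta=\Phi(u,v),\qquad \ip{u'}\Theta=\Phi(u',v).
\]
After this change of variables, the second term takes the form
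\[
\int_{\{\ip uv\ip{u'}v<0\}}\ip uv^i\ip{u'}v^j\,b(u,e,r,v)\,dv ,
\]
where $b$ is smooth and depends tamely on $(\Phi,a)$. Write
$v=y+\varrho(e\cos\theta-u\sin\theta)$ with $y\perp u,e$ and
$\varrho=\sqrt{1-|y|^2}$. Then
\[
dv=dy\,d\theta,\qquad \ip uv=-\varrho\sin\theta,\qquad
\ip{u'}v=\varrho\sin(r-\theta),
\]
and the domain of integration is $\theta\in(0,r)\cup(\pi,\pi+r)$. The
substitutions $\theta=\tau r$ and $\theta=\pi+\tau r$, $0<\tau<1$, give
\eqref{split} with $\|N_1\|_{C^k}\le C_k\|b\|_{C^k}$.

Conjugation by $g$ rotates the arguments of $N_0$ and $N_1$ and leaves $r$
unchanged. A commutator with a rotation field therefore differentiates $N_0$ and
$N_1$ once. All assertions now follow if we prove, for arbitrary kernels of the
form \eqref{split}, that
\begin{equation}\label{opbound}
\|N\|_{H^s\to H^{s+n-1+l}}\le C\big(\|N_0\|_{C^M}+\|N_1\|_{C^M}\big)
\end{equation}
for some $M=M(n,s)$. Assume that the sum of the two norms on the right is $1$.
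The term $N_0$ and the part of the kernel away from the diagonal are bounded in
$C^M$, and so satisfy \eqref{opbound} for large $M$. By a partition of unity,
the rest is a finite sum of compactly supported kernels $\kappa(x,x-x')$ in
local coordinates. With $z=x-x'$, both $e$ and $r/|z|$ are smooth functions of
$(x,z/|z|,|z|)$. Hence
\[
|\partial_x^\alpha\partial_z^\beta\kappa(x,z)|\le C|z|^{l-|\beta|},\qquad
|\alpha|+|\beta|\le M .
\]
Take $M=2m$ and decompose $\kappa$ smoothly into pieces with
$|z|\asymp2^{-\nu}$. The Fourier transform in $(x,z)$ of such a piece is at most
\[
C(1+|\eta|)^{-m}\,2^{-\nu(n-1+l)}(1+2^{-\nu}|\xi|)^{-m}.
\]
For $m>n-1+l$, summation gives
$|\hat\kappa(\eta,\xi)|\le C(1+|\eta|)^{-m}(1+|\xi|)^{-(n-1+l)}$. On the Fourier
side the operator has the kernel $\hat\kappa(\eta-\xi,\xi)$, up to a constant.
For $m$ large, the inequalities of Peetre and Young now yield \eqref{opbound}.
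\end{proof}

\begin{lemma}\label{sobolev}
For $-n/2-j\le s\le n$, the operator $R_j[\Phi,a]$ is bounded from $H^s$ to
$H^{s+n/2+j}$, uniformly for $(\Phi,a)$ near a given pair $(\Phi_0,a_0)$.
\end{lemma}

\begin{proof}
Let $R=R_0[\Phi,a]$. By a partition of unity we may assume that $a$ vanishes for
$u$ outside a small cap. Lemma~\ref{kernel} then applies to $RR^*$ and gives
\[
\|R^*h\|_{L^2}^2=\ip{RR^*h}h\le C\|h\|^2_{H^{-n/2}} .
\]
By duality, $R:L^2\to H^{n/2}$ is bounded. Exchanging $u$ and $v$ shows that
$R:H^{-n/2}\to L^2$ is bounded too.

Let $Z$ be a vector field in $u$, or the derivative in a parameter on which
$\Phi$ and $a$ depend smoothly. Put
$W=(Z\Phi)\nabla_v\Phi/(\Phi^2+|\nabla_v\Phi|^2)$; the denominator is close to
$1$. Then $Z\sgn\Phi=\ip W{\nabla_v\sgn\Phi}$ as distributions, so
\begin{equation}\label{commute}
Z(Rf)=\int_S\sgn(\Phi)\big(f\,Za-\operatorname{div}_v(afW)\big)\,dv .
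\end{equation}
The right side is a sum of operators of the same type applied to $f$ and to the
functions $Xf$. By induction, $R:H^k\to H^{k+n/2}$ is bounded for
$k=0,\dots,n$. Interpolation completes the case $j=0$.

For $j=1$ we use $R_1[\Phi,a]=R_0[\Phi,\Phi a]$ and
$ZR_1[\Phi,a]=R_0[\Phi,Z(\Phi a)]$. These give the assertion for
$-n/2\le s\le n$. The case $s=-n/2-1$ is dual to the case $s=0$ for the adjoint,
and interpolation gives the rest.
\end{proof}

The last estimate of this section is where convexity enters. Its proof uses
Hedberg's device of optimizing a scale pointwise \cite{Hed}.

\begin{lemma}\label{interp}
Let $w=\gamma_L-\gamma$, where $\gamma_L$ is the gauge of a convex body and
$\gamma\in C^2(S)$. If $|w|\le1$ on $S$, then
\[
\int_S|w|^3\,dv\le C\|w\|_{H^{-1}}^2,
\]
where $C$ depends only on $n$ and on a bound for $\|\gamma\|_{C^2}$.
\end{lemma}

\begin{proof}
Extend functions on $S$ homogeneously of degree $1$. Fix a smooth radial
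probability density $\eta$ supported in the unit ball of $\R^{n-1}$. For
$v\in S$ and $0<t\le1$, put
\[
J_tf(v)=\int_{v^\perp}f(v+ty)\,\eta(y)\,dy .
\]
Midpoint convexity and Jensen's inequality give
$2J_{t/2}\gamma_L-J_t\gamma_L\le\gamma_L\le J_t\gamma_L$. Taylor's formula gives
$|J_t\gamma-\gamma|\le Ct^2$. Hence
\[
|w|\le2|J_{t/2}w|+|J_tw|+Ct^2 .
\]
As an integral operator on $S$, $J_t$ has a smooth kernel supported in the cap
of radius $t$ about $v$. This kernel and its gradient are at most $Ct^{-n}$.
Write $w=\psi-\Delta\psi$, so that $\|\psi\|_{H^1}=\|w\|_{H^{-1}}$, and let
$\psi^*$ be the Hardy--Littlewood maximal function of $|\psi|+|\nabla\psi|$. An
integration by parts gives $|J_tw|\le Ct^{-1}\psi^*$. Thus, with some
$C_1\ge1$,
\[
|w(v)|\le C_1\big(t^{-1}\psi^*(v)+t^2\big),\qquad 0<t\le1 .
\]
Where $w(v)\neq0$, choose $t^2=|w(v)|/(2C_1)$. This yields
$|w|^{3/2}\le C\psi^*$, and the maximal operator is bounded on $L^2$.
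\end{proof}

\section{Existence and Uniqueness of Solutions to the Flotation Problem}

Fix an origin-symmetric body $K_0$ of class $C^\infty_+$ with gauge $\gamma_0$.
Below, $\gamma$ ranges over a neighborhood of $\gamma_0$ in $C^\infty(S)$, which
will be shrunk finitely many times, and $K$ is the $C^\infty_+$ body with gauge
$\gamma$. For small $p\in C^\infty(S)$, put
\[
\Phi(u,v)=\ip uv-p(u)\gamma(v),\qquad
F_j(\gamma,p)(u)=\int_K\sigma_j\big(\ip xu-p(u)\big)\,dx .
\]
The substitution $x=v/s$ gives
\begin{equation}\label{polar}
F_j(\gamma,p)(u)=\int_S\int_{\gamma(v)}^\infty
\sigma_j\big(\ip uv-s\,p(u)\big)\,s^{-n-1-j}\,ds\,dv ,
\end{equation}
and this formula holds for non-smooth gauges as well. Now apply the divergence
theorem to the field $\sigma_j(\ip xu-p(u))\,(x-p(u)u)$ on each side of the
hyperplane $\ip xu=p(u)$, to which $x-p(u)u$ is tangent. We obtain
\[
F_j(\gamma,p)(u)=\frac1{n+j}\int_S\sigma_j(\Phi)\,\gamma^{-n-j}
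\big(1-p(u)\ip u{\gamma v+\nabla\gamma}\big)\,dv .
\]
By Lemma~\ref{tame}, $F_0$ and $F_1$ are smooth tame. Write $R_j=R_j[\Phi,1]$.
From \eqref{polar} and the definition of $F_j$,
\[
D_\gamma F_j\,\dot\gamma=-R_j(\gamma^{-n-1-j}\dot\gamma),\qquad
D_pF_0\,\dot p=-2\alpha\dot p,\qquad D_pF_1\,\dot p=-F_0\,\dot p,
\]
where $\alpha(u)>0$ is the area of the section of $K$ by the hyperplane. The
function $\alpha=-\frac12D_pF_0\,1$ is smooth tame in $(\gamma,p)$.

For odd $p$, the function $F_0$ is odd and $\alpha$ is even. So
Theorem~\ref{NM}(2) applies to $(\gamma,p)\mapsto(\gamma,F_0(\gamma,p))$ near
$(\gamma_0,0)$. It shows that $\gamma\mapsto p_K$ is smooth tame. From now on
$p=p_K$. Then $\Phi$ is odd in $u$, and $\Phi\to\Phi_0$ as $\gamma\to\gamma_0$.
The map
\[
P(\gamma)=p_K+q_K\in C^\infty(S)
\]
is smooth tame, with odd part $p_K$ and even part $q_K=F_1(\gamma,p_K)$. Since
$F_0(\gamma,p_K)=0$, its derivative is given by
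\begin{equation}\label{DP}
\dot p=-\frac1{2\alpha}R_0f,\qquad \dot q=-R_1(f/\gamma),\qquad
\text{where } f=\gamma^{-n-1}\dot\gamma .
\end{equation}
We therefore have to invert the operator
\[
Tf=R_0f+R_1(f/\gamma),
\]
whose two terms are odd and even respectively. Put
\[
Y=H^{n/2}_{\rm odd}\oplus H^{n/2+1}_{\rm even},\qquad
Y'=H^{-n/2}_{\rm odd}\oplus H^{-n/2-1}_{\rm even}.
\]
If $h_0$ and $h_1$ are the odd and even parts of $h$, then
$T^*h=R_0^*h_0+\gamma^{-1}R_1^*h_1$. For $\gamma=\gamma_0$, the operator $T$ is
$T_0f=\HH f+\CC(f/\gamma_0)$. As $\gamma_0$ is even, \eqref{iso} shows that
$T_0:L^2\to Y$ is an isomorphism.

\begin{lemma}\label{normal}
Let $m\in C^\infty(S)$ act by multiplication.
\begin{itemize}
\item[\rm(1)] The operator $TmT^*:Y'\to Y$ is bounded and depends continuously
on $\gamma$ in the operator norm.
\item[\rm(2)] For $\gamma$ near $\gamma_0$, the operator $A=TT^*$ is invertible
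on $C^\infty(S)$, with a smooth tame family of inverses. Moreover, uniformly in
$\gamma$,
\begin{equation}\label{dual}
\|h_0\|_{H^{1-n/2}}+\|h_1\|_{H^{-n/2}}\le C\|T^*h\|_{H^1},\qquad
h\in C^\infty(S).
\end{equation}
\item[\rm(3)] If $m(v)+m(-v)>0$ on $S$, then for $\gamma$ near $\gamma_0$ the
operator $R_1mR_1^*$ is invertible on $C^\infty_{\rm even}(S)$, with a smooth
tame family of inverses.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The function $TmT^*h$ is the sum over $i,j\in\{0,1\}$ of
\[
\int_S\int_S\sigma_i(\Phi(u,v))\,\sigma_j(\Phi(u',v))\,
m(v)\gamma(v)^{-i-j}h_j(u')\,dv\,du' .
\]
The integrand is even in $u'$. So we may multiply it by $2\zeta(\ip u{u'})$,
where $\zeta$ is smooth, $\zeta(t)+\zeta(-t)=1$, and $\zeta(t)=0$ for
$t\le-1/2$. Now Lemma~\ref{kernel} applies with $s=-n/2-j$.

(2) Since $T_0T_0^*:Y'\to Y$ is an isomorphism, (1) shows that $A^{-1}:Y\to Y'$
exists and is uniformly bounded for $\gamma$ near $\gamma_0$. Let $y$ be smooth
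and $h=A^{-1}y$. By Lemma~\ref{kernel}, $gh=(gAg^{-1})^{-1}gy$ is a smooth
$Y'$-valued function of $g\in O(n)$. Hence $h$ is smooth.

Let $|h|_k$ be the sum of the $Y'$ norms of all derivatives of $h$ of order at
most $k$ along rotation fields. Differentiate $Ah=y$, and use the commutator
bounds of Lemma~\ref{kernel} together with the tame dependence of $\Phi$ on
$\gamma$. With $M$ independent of $k$, this gives
\[
|h|_k\le C_k\Big(\|y\|_{C^{k+M}}
+\sum_{i=1}^k\big(1+\|\gamma\|_{C^{i+M}}\big)|h|_{k-i}\Big).
\]
We may assume that $\|\gamma\|_{C^M}$ is bounded. Induction on $k$ and the
interpolation inequality
\[
\|f_1\|_{C^{i+M}}\|f_2\|_{C^{k-i+M}}\le
C_k\big(\|f_1\|_{C^{k+M}}\|f_2\|_{C^M}+\|f_1\|_{C^M}\|f_2\|_{C^{k+M}}\big)
\]
then yield
\[
|h|_k\le C_k\big(\|y\|_{C^{k+M}}+\|\gamma\|_{C^{k+M}}\|y\|_{C^M}\big).
\]
By the Sobolev embedding theorem this is a tame estimate. Along a convergent
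sequence of pairs $(\gamma,y)$, the solutions $h$ converge in $Y'$ and are
bounded in each $C^k$, so they converge in $C^\infty$. The family $A$ is smooth
tame by Lemma~\ref{tame}, and Theorem~\ref{NM}(1) applies.

For \eqref{dual}, let $y=T(T^*h)$. Then $Xh=A^{-1}(Xy-[X,A]h)$, so
\[
|h|_1\le C\Big(\|y\|_Y+\sum_X\|Xy\|_Y\Big)\le C\|T^*h\|_{H^1}
\]
by Lemma~\ref{sobolev} with $s=1$.

(3) At $\gamma_0$ the operator is $\CC m\CC=\CC m_{\rm even}\CC$, which is an
isomorphism from $H^{-n/2-1}_{\rm even}$ onto $H^{n/2+1}_{\rm even}$. The proofs
of (1) and (2) apply to this single block.
\end{proof}

\begin{lemma}\label{injective}
For $\gamma$ near $\gamma_0$, the operator $T$ is injective on $L^2$.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities independent of $f$ that tend to $0$ as
$\gamma\to\gamma_0$. Let $\chi$ be a smooth function supported in an open cap of
radius $\pi/12$. The operator $B=T_0\chi T_0^{-1}$ is bounded on $Y$. Put
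$Q=T\chi-BT:L^2\to Y$. Then
\[
QQ^*=T\chi^2T^*-B\,T\chi T^*-T\chi T^*B^*+B\,TT^*B^* .
\]
By Lemma~\ref{normal}(1), the right side is norm continuous in $\gamma$, and it
vanishes at $\gamma_0$. Hence $\|Q\|=o(1)$. If $Tf=0$, it follows that
\begin{equation}\label{almost}
\|R_0\chi f\|_{H^{n/2}}\le\|T\chi f\|_Y=\|Qf\|_Y\le o(1)\|f\|_{L^2}.
\end{equation}

Let $\tilde\chi$ be a smooth function that equals $1$ on the closed hemisphere
concentric with the cap and is supported in the concentric cap of radius
$2\pi/3$. The $L^2$ norm of $\chi f$ is $\sqrt2$ times that of its odd part.
Also $\HH^2\chi f$ is odd, so its $H^n$ norm is controlled on a hemisphere.
Thus \eqref{iso} gives
\[
\|\chi f\|_{L^2}\le C\|\HH^2\chi f\|_{H^n}
\le C\|\tilde\chi\,\HH^2\chi f\|_{H^n}.
\]
By Lemma~\ref{kernel} with $u$ and $v$ exchanged, $\tilde\chi R_0^*R_0\chi$
tends to $\tilde\chi\HH^2\chi$ in the norm of operators from $L^2$ to $H^n$. By
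Lemma~\ref{sobolev}, $R_0^*:H^{n/2}\to H^n$ is uniformly bounded. Using
\eqref{almost}, we obtain
\[
\|\chi f\|_{L^2}\le C\|R_0\chi f\|_{H^{n/2}}+o(1)\|f\|_{L^2}
\le o(1)\|f\|_{L^2}.
\]
Summing over a fixed finite partition of unity gives
$\|f\|_{L^2}\le o(1)\|f\|_{L^2}$. So $f=0$ once $\gamma$ is close to $\gamma_0$.
\end{proof}

Consequently $T$ is bijective on $C^\infty(S)$, with the smooth tame inverse
$T^*A^{-1}$. Then $T^*=T^{-1}A$ is bijective on $C^\infty(S)$ as well. We can
now compare $K$ with an arbitrary convex body.

\begin{lemma}\label{unique}
There is a $\delta>0$ with the following property for all $\gamma$ near
$\gamma_0$. If a convex body $L$ contains the origin in its interior and
satisfies $p_L=p_K$, $q_L=q_K$ and $|\gamma_L-\gamma|\le\delta$ on $S$, then
$L=K$.
\end{lemma}

\begin{proof}
Let $w=\gamma_L-\gamma$ and $\delta\le\min\{1,\frac14\min\gamma_0\}$. The
constants below do not depend on $\gamma$, $L$ or $\delta$. Given
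$\phi\in C^\infty(S)$, choose a smooth $h$ with $T^*h=\gamma^{n+1}\phi$. For
$|s|\le\delta$, put $\Phi_s(u,v)=\Phi(u,v)-s\,p(u)$ and
\[
U(s,\cdot)=\sum_{j=0}^1(\gamma+s)^{-n-1-j}R_j[\Phi_s,1]^*h_j .
\]
Then $U(0,\cdot)=\phi$. By hypothesis, $F_j(\gamma_L,p)=F_j(\gamma,p)$ for
$j=0,1$. Integrate these equations against $h_j$, add them, and use
\eqref{polar}. The result is
\begin{equation}\label{layer}
\int_S\int_0^{w(v)}U(s,v)\,ds\,dv=0 .
\end{equation}

We next estimate $\partial_sU$. We have
$\partial_sR_1[\Phi_s,1]^*h_1=-R_0[\Phi_s,p]^*h_1$. By \eqref{commute},
$\partial_sR_0[\Phi_s,1]^*h_0$ is a sum of operators $R_0[\Phi_s,a]^*$ applied
to $h_0$ and to the functions $Xh_0$. As $\gamma\to\gamma_0$, the phases
$\Phi_s$ tend to $\ip uv$ and the amplitudes $p$ and $a$ tend to $0$, uniformly
in $s$. So Lemma~\ref{sobolev} and \eqref{dual} give
\[
\|\partial_sU(s,\cdot)\|_{L^2}\le
C\big(\|h_0\|_{H^{1-n/2}}+\|h_1\|_{H^{-n/2}}\big)\le C\|\phi\|_{H^1}.
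\]
By \eqref{layer} and the Cauchy--Schwarz inequality, first in $s$ and then in
$v$,
\begin{align*}
\Big|\int_Sw\phi\,dv\Big|
&=\Big|\int_S\int_0^{w(v)}\big(U(s,v)-U(0,v)\big)\,ds\,dv\Big|\\
&\le\int_S|w|^{3/2}\Big(\int_{-\delta}^\delta|\partial_sU|^2\,ds\Big)^{1/2}dv
\le C\delta^{1/2}\Big(\int_S|w|^3\,dv\Big)^{1/2}\|\phi\|_{H^1}.
\end{align*}
Take the supremum over $\|\phi\|_{H^1}\le1$ and apply Lemma~\ref{interp}. We get
$\|w\|_{H^{-1}}\le C\delta^{1/2}\|w\|_{H^{-1}}$, so $w=0$ if $\delta$ is small.
\end{proof}

We restate Theorem~\ref{general} before proving it.

\begin{theo}
Let $K_0$ be an origin-symmetric convex body of class $C^\infty_+$. For all odd
$p$ and even $q$ in a neighborhood of $(0,q_{K_0})$, exactly one convex body $K$
solves \eqref{eq}. It is of class $C^\infty_+$ and depends smoothly on $(p,q)$.
\end{theo}

\begin{proof}
By \eqref{DP} and Lemmas~\ref{normal} and~\ref{injective}, the derivative
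$DP(\gamma)$ has the smooth tame inverse
\[
\dot p+\dot q\longmapsto-\gamma^{n+1}T^*A^{-1}(2\alpha\dot p+\dot q).
\]
By Theorem~\ref{NM}(2), $P$ maps a neighborhood of $\gamma_0$, on which
Lemma~\ref{unique} holds, diffeomorphically onto a neighborhood $\mathcal V$ of
$q_{K_0}$. This proves existence, regularity and smooth dependence.

Let $\delta$ be as in Lemma~\ref{unique}. By Lemma~\ref{compact}, we can shrink
$\mathcal V$ so that every convex body $L$ with $p_L+q_L\in\mathcal V$ contains
the origin in its interior and satisfies $|\gamma_L-\gamma_0|\le\delta/2$. If
$K$ is the smooth solution with the same data as $L$, then
$|\gamma_L-\gamma_K|\le\delta$, and Lemma~\ref{unique} gives $L=K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $c=\lambda^{n+1}q_{B^n}$. For large $c$, Theorem~\ref{general} with
$K_0=B^n$ applies to the pair $(p/\lambda,q_{B^n})$. By \eqref{equiv}, dilation
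by $\lambda$ gives a unique convex body $K$ with $p_K=p$ and $q_K\equiv c$. It
is of class $C^\infty_+$, and it is an Ulam body by Lemma~\ref{float}. For
$g\in G$, the body $gK$ has the same data, so $gK=K$. If $G$ has no non-zero
fixed point, then the centroid of $K$ is the origin. If in addition $p\ne0$,
then $p$ is not linear, so $K$ has no center of symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
(1) If all orbits are origin-symmetric, then so is every $G$-invariant Ulam body
$K$. Then $p_K=0$ and $\CC\rho_K^{n+1}$ is constant, so $K$ is a ball by
\eqref{iso}. Otherwise, apply Theorem~\ref{main} to the function of
Construction~\ref{C1}. The resulting body is not a ball, because $p_K$ is not
linear.

(2) If $-I\in G$, then by (1) a $G$-invariant Ulam body is a ball, whose
symmetry group is infinite. If $-I\notin G$, apply Theorem~\ref{main} to the
function $p$ of Construction~\ref{C2}. Suppose that the isometry
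$x\mapsto gx+z$ preserves the resulting $G$-invariant body. By \eqref{equiv},
$p(u)=p(g^{-1}u)+\ip zu$. Since $p$ is orthogonal to linear functions, $z=0$.
Hence $g$ preserves $p$, and so $g\in G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
There is no uniqueness to appeal to here, so we work within the $G$-invariant
class. Let $K_0=B^n$. Choose a smooth $m\ge0$ whose zero set is $\Omega$, and
make it $G$-invariant by Haar averaging. Then $m(v)+m(-v)>0$ on $S$. For
$G$-invariant $(\beta,\psi)$ near $(1,0)$, let $K$ be the body with gauge
$\gamma=\beta+m\psi$. The map $(\beta,\psi)\mapsto(\beta,q_K)$ is smooth tame,
and $q_K$ is even and $G$-invariant. By \eqref{DP} and Lemma~\ref{normal}(3),
its derivative has the smooth tame right inverse
$(\dot\beta,\dot q)\mapsto(\dot\beta,\dot\psi)$, where
\[
\dot\psi=-\gamma^{n+2}R_1^*(R_1mR_1^*)^{-1}
\big(\dot q+R_1(\gamma^{-n-2}\dot\beta)\big).
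\]
All operators in this formula commute with $G$, so $\dot\psi$ is $G$-invariant.
By Theorem~\ref{NM}(3), for each $G$-invariant $\beta$ near $1$ there is a
$G$-invariant $\psi$ for which $K$ is of class $C^\infty_+$ and $q_K=q_{B^n}$.
This $K$ is a $G$-invariant Ulam body with $\rho_K=1/\beta$ on $\Omega$. It
remains to take for $\beta$ the reciprocal of the given function.
\end{proof}

\end{document}
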